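# Uniformisation of solvable Lie groups with left-invariant complex structure, and of pseudoconvex homogeneous manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all connected Lie groups with a left-invariant complex structure that are biholomorphic to $\mathbb C^n$. For simply connected solvable groups we also decide exactly when the manifold is Stein. In that case it is the product of a bounded homogeneous domain and $\mathbb C^k$. Both answers are read off from one quadratic form on the Lie algebra. We also prove a splitting theorem for all pseudoconvex manifolds that are homogeneous under a real Lie group.

## 1. Introduction

### Previous results

Let $J$ be a left-invariant complex structure on a simply connected Lie group $G$ of dimension $2n$.

* If $G$ is nilpotent, then $(G,J)\cong\mathbb C^n$. This was conjectured by Hasegawa [Ha], proved by Kanda [K1] for nilpotent $J$, and proved in general by Hasegawa, Rollenske, Sillari, Tomassini and Wehler [HRSTW]. They show that a map constructed by Snow [Sn] is a polynomial biholomorphism.
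* If $G$ is solvable, Snow's map presents $(G,J)$ as the universal cover of a domain in $\mathbb C^n$. Hasegawa conjectured that $(G,J)$ is Stein when $G$ is also unimodular. Kanda [K2] disproved this.

To my knowledge, no criterion was known for $(G,J)$ to be $\mathbb C^n$, or to be Stein, for general solvable $G$.

For complex manifolds homogeneous under a real Lie group, there are structure theorems in the Kobayashi hyperbolic case [Na] and in the presence of an invariant Kähler metric [DN]. See [Wi] for the Kobayashi pseudodistance in general. Pseudoconvex homogeneous manifolds of *complex* Lie groups are studied in [GMO, Gi].

### New results

For a real Lie algebra $\mathfrak g$ with complex structure $J$, define the quadratic form
$$b(x)=\operatorname{tr}(\operatorname{ad}_x^2)+\operatorname{tr}\big((J\operatorname{ad}_x)^2\big)=\tfrac12\operatorname{tr}\big([J,\operatorname{ad}_x]^2\big).$$

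**Theorem 1.** *Let $G$ be any connected Lie group of dimension $2n$ with a left-invariant complex structure $J$. Then $(G,J)$ is biholomorphic to $\mathbb C^n$ if and only if $G$ is simply connected and solvable and*
$$\operatorname{tr}(J\operatorname{ad}_y)=0\quad\text{for all }y\in[\mathfrak g,\mathfrak g].$$
*The trace condition is equivalent to $b=0$. When these conditions hold, Snow's map is a biholomorphism.*

**Theorem 2.** *Let $G$ be simply connected and solvable, with a left-invariant complex structure $J$. The following are equivalent.*

1. *$(G,J)$ is Stein.*
2. *$b$ is positive semidefinite.*
3. *$(G,J)\cong D\times\mathbb C^k$ for some $k$ and some bounded homogeneous domain $D$.*

*In this case $2k$ is the dimension of the radical of $b$.*

We allow $D$ to be a point. A complex manifold is *pseudoconvex* if it has a continuous plurisubharmonic (psh) exhaustion function. Stein manifolds are pseudoconvex.

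**Theorem 3.** *Let $X$ be a connected pseudoconvex manifold on which a real Lie group acts transitively by biholomorphisms. Then $X\cong D\times F$, where $D$ is a bounded homogeneous domain and $F$ is homogeneous under a connected complex Lie group. If $X$ is contractible, then $F\cong\mathbb C^k$.*

**Corollary 4.** *Let $G$ be simply connected and solvable of dimension $2n$. Suppose all eigenvalues of all $\operatorname{ad}_x$ lie in $i\mathbb R$ (equivalently, $G$ has polynomial growth). Then $(G,J)\cong\mathbb C^n$ for every left-invariant complex structure $J$.*

The nilpotent case is the one in which all these eigenvalues are zero. For compact quotients we obtain the following corrected form of Hasegawa's Stein conjecture.

**Corollary 5.** *Let $M=\Gamma\backslash(G,J)$, where $\Gamma$ is a lattice in a simply connected solvable group $G$ and $J$ is left-invariant.*

* *The universal cover of $M$ is Stein if and only if the canonical bundle $K_M$ is pseudo-effective.*
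* *The universal cover is $\mathbb C^n$ if and only if the first Bott–Chern class of $M$ vanishes. In particular, this holds if $K_M$ is trivial or torsion.*

## 2. Conventions and quoted results

We write $G_{\mathbb C}$ for the simply connected group with Lie algebra $\mathfrak g_{\mathbb C}$. Suppose $G$ acts on $X$ by biholomorphisms. Then $\xi_X$ denotes the vector field generated by $\xi\in\mathfrak g$, and we put $(\xi+i\eta)_X=\xi_X+J\eta_X$. These are real vector fields with holomorphic local flows.

**(Q1)** Connected Lie subgroups of a simply connected solvable Lie group are closed and simply connected [Va, Theorem 3.18.12]. Let $Q\subset L$ be connected complex subgroups of a simply connected complex solvable group $R$. Then $L/Q$ is biholomorphic to some $\mathbb C^d$ [HO, p. 174], and so is $R/L$. By Grauert's Oka principle [Gr], the bundle $R/Q\to R/L$ is holomorphically trivial.

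**(Q2)** (Palais [Pa].) An infinitesimal action of a finite-dimensional Lie algebra that is spanned by elements with complete vector fields integrates to an action of the simply connected group.

**(Q3)** A complex manifold with a bounded smooth strictly psh function is Kobayashi hyperbolic (Sibony [Si]). A connected homogeneous hyperbolic manifold is biholomorphic to a homogeneous Siegel domain (Nakajima [Na]). Such a domain is convex and is biholomorphic to a bounded homogeneous domain.

**(Q4)** We use the following classical facts [Hö].

* A domain in $\mathbb C^n$ is Stein if and only if it is pseudoconvex.
* On a Stein Riemann domain, minus the logarithm of the boundary distance is psh.
* Increasing unions of pseudoconvex domains in $\mathbb C^n$ are pseudoconvex.
* Connected pseudoconvex tube domains are convex.
* The Levi condition holds at smooth boundary points of pseudoconvex domains.

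We will also use **Liouville's theorem** in the following form. On a manifold homogeneous under a connected complex Lie group, every psh function that is bounded above is constant. Indeed, it is constant on the orbits of all complex one-parameter subgroups. In particular, bounded holomorphic functions are constant.

## 3. Proof of Theorem 3

Let $V$ be a complete real vector field on $X$ whose flow $e^{sV}$ consists of biholomorphisms. Let $\psi_s$ be the local flow of $JV$, and let $T_V(x)\in(0,\infty]$ be its forward existence time from $x$. The function $T_V$ is lower semicontinuous. The two flows commute, and
$$\varphi_t(x)=e^{(\operatorname{Re}t)V}\psi_{\operatorname{Im}t}(x)$$
is holomorphic on the open set $\{-T_{-V}(x)<\operatorname{Im}t<T_V(x)\}$.

For Stein manifolds the next lemma is due to Forstnerič [Fo]; see also [AFR]. We include a proof.

**Lemma 6.** *If $X$ is pseudoconvex, then $-T_V$ is psh or identically $-\infty$.*

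*Proof.* Let $\gamma$ be a holomorphic map from a neighbourhood of the closed unit disc $\bar\Delta$ to $X$. Let $h$ be a polynomial with $0<\operatorname{Re}h<T_V\circ\gamma$ on $\partial\Delta$. Then $\operatorname{Re}h>0$ on $\bar\Delta$, and
$$I=\{\lambda\in[0,1]:\lambda\operatorname{Re}h<T_V\circ\gamma\text{ on }\bar\Delta\}$$
is a relatively open interval containing $0$.

For $\lambda\in I$ consider the holomorphic disc $f_\lambda(z)=\varphi_{i\lambda h(z)}(\gamma(z))$. For $z\in\partial\Delta$ this formula makes sense for all $\lambda\in[0,1]$. So the boundaries of these discs lie in one compact set. By the maximum principle for the exhaustion function, the whole discs lie in one compact set.

Thus, for each $z\in\bar\Delta$, the points $\psi_{\lambda\operatorname{Re}h(z)}(\gamma(z))$ with $\lambda\in I$ stay in a compact set. It follows that $(\sup I)\operatorname{Re}h(z)<T_V(\gamma(z))$. Hence $I=[0,1]$, and $T_V(\gamma(0))>\operatorname{Re}h(0)$.

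Since $T_V\circ\gamma$ is positive and lower semicontinuous, the supremum of $\operatorname{Re}h(0)$ over all such $h$ is the mean of $T_V\circ\gamma$ over $\partial\Delta$. This gives the mean value inequality. ∎

Now write $X=G/H$ with $G$ connected and base point $o$. We use the foliation along which bounded psh functions degenerate. It is a variant of the foliation used in [GMO], following Hirschowitz.

### Step 1. The foliation

Let $\mathcal P$ be the set of bounded smooth psh functions on $X$. Let $E_x\subset T_xX$ be the intersection of the kernels of the forms $(i\partial\bar\partial u)_x$ for $u\in\mathcal P$. Then $E$ is a $G$-invariant, hence smooth, complex subbundle of $TX$.

Since $\mathcal P$ is closed under sums, there is $u_0\in\mathcal P$ such that $\omega_0=i\partial\bar\partial u_0$ has kernel exactly $E_o$ at $o$. By semicontinuity of the rank, $\ker\omega_0=E$ near $o$. As $\omega_0$ is closed, $E$ is integrable near $o$, and hence everywhere.

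If $u\in\mathcal P$, then $e^u\in\mathcal P$. Comparing the two Levi forms gives $du|_E=0$.

*Every bounded psh function $u$ is constant on the leaves.* To see this, let $\rho\ge0$ be smooth and compactly supported on $G$. The function $x\mapsto\int_G\rho(g)u(gx)\,dg$ belongs to $\mathcal P$; it is smooth because its pull-back to $G$ is a convolution. Such functions approximate $u$ in $L^1_{\rm loc}$. So in a foliation chart $u$ agrees almost everywhere with a function of the transverse variables. A psh function satisfies $u(x)=\operatorname{ess\,lim\,sup}_{y\to x}u(y)$, so $u$ itself depends only on the transverse variables.

Apply this to $\max(-T_{\xi_X},-c)$ for all $c>0$. By Lemma 6 we obtain:
$$T_{\xi_X}\text{ is constant on each leaf, for every }\xi\in\mathfrak g.\tag{1}$$

The pull-back of $E$ to $G$ is left-invariant and integrable. Hence $\mathfrak k=\{\xi\in\mathfrak g:\xi_X(o)\in E_o\}$ is a subalgebra, and it is normalised by $H$. Let $K^\circ$ be the corresponding connected subgroup and put $K=K^\circ H$. The leaf through $o$ is $F=K^\circ o=Ko$.

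### Step 2. The leaf is homogeneous under a complex group

Let $\xi\in\mathfrak k$. Both $\xi_X$ and $J\xi_X$ are tangent to $F$. For $x\in F$ and small $s>0$ we have $\psi_s(x)\in F$ and $T_{\xi_X}(\psi_sx)=T_{\xi_X}(x)-s$. By (1), $T_{\xi_X}=\infty$ on $F$. The same holds for $-\xi$, so $\psi_s(x)$ exists for all real $s$.

This curve stays in $F$. Indeed, the set
$$\{x:\xi_X(x)\in E_x\}=\{go:\operatorname{Ad}(g^{-1})\xi\in\mathfrak k\}$$
is closed and is a union of leaves, to each of which $J\xi_X$ is tangent. The set of times at which the curve lies in it is therefore open and closed. So the curve is everywhere tangent to $E$.

By (Q2), the simply connected group with Lie algebra $\mathfrak k_{\mathbb C}$ acts holomorphically on $F$. Its orbits are open, so the action is transitive. In particular, Liouville's theorem holds on $F$.

### Step 3. The transverse complex structure is constant along the leaf

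Arguments of this type occur in the theory of Monge–Ampère foliations; compare [BB].

For $x\in F$, evaluation identifies $\mathfrak g/\mathfrak k$ with $T_xX/E_x$. This defines a complex structure $J_x$ on $\mathfrak g/\mathfrak k$. Its $(-i)$-eigenspace is $\mathfrak l_x/\mathfrak k_{\mathbb C}$, where
$$\mathfrak l_x=\{\zeta\in\mathfrak g_{\mathbb C}:\zeta_X(x)\in E_x\}.$$
The space $\mathfrak l_x$ is the kernel of a holomorphic surjection from $F\times\mathfrak g_{\mathbb C}$ onto the normal bundle of $F$. So it depends holomorphically on $x\in F$.

Let $W$ be a local section of $E$. Then $\mathcal L_W\omega_0=0$, and $[W,\xi_X]$ is a section of $E$ for every $\xi\in\mathfrak g$. Hence $\omega_0(\xi_X,\eta_X)$ is constant on $F$ for all $\xi,\eta\in\mathfrak g$. These constants define a symplectic form $\beta$ on $\mathfrak g/\mathfrak k$. Since $\omega_0$ is a semipositive $(1,1)$-form, every $J_x$ is compatible with $\beta$.

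The $(-i)$-eigenspaces of the $\beta$-compatible complex structures form an open subset of the complex Lagrangian Grassmannian. This subset is the Siegel upper half-space, which is biholomorphic to a bounded domain. By Liouville's theorem, $J_x$ and $\mathfrak l_x=:\mathfrak l$ do not depend on $x\in F$.

Thus $\mathfrak l$ consists of all $\zeta$ such that $\zeta_X$ is tangent to $F$. It is therefore an $\operatorname{Ad}(K)$-invariant complex subalgebra, and $\mathfrak l\cap\mathfrak g=\mathfrak k$.

### Step 4. The leaf space is a bounded homogeneous domain

The group $N=\{g\in G:\operatorname{Ad}(g)\mathfrak l=\mathfrak l\}$ is closed and contains $K$. We claim that its Lie algebra $\mathfrak n$ equals $\mathfrak k$.

Let $\xi\in\mathfrak n$, and choose $\eta\in\mathfrak g$ with $\eta_X(o)=J\xi_X(o)$. Then $\eta-i\xi\in\mathfrak l$, so $\eta\in\mathfrak n$. Moreover
$$[\xi,\eta]=[\xi,\eta-i\xi]\in\mathfrak l\cap\mathfrak g=\mathfrak k,\qquad[\eta,\mathfrak k]\subset\mathfrak k.$$
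Hence $\operatorname{Ad}(\exp(-t\eta))\xi\equiv\xi$ modulo $\mathfrak k$. It follows that the map
$$c:\mathbb C\to X,\qquad c(s+it)=\exp(s\xi)\exp(t\eta)\,o$$
satisfies $\partial_tc\equiv J\partial_sc$ modulo $E$.

Since $du_0$ vanishes on $E$, we get $d^c(u_0\circ c)=c^*d^cu_0$. Therefore
$$i\partial\bar\partial(u_0\circ c)=c^*\omega_0=\omega_0(\partial_sc,J\partial_sc)\,ds\wedge dt\ge0.$$
So $u_0\circ c$ is bounded and subharmonic on $\mathbb C$, hence constant. Evaluating at $0$ gives $\xi_X(o)\in\ker(\omega_0)_o=E_o$. This proves the claim.

Thus $K$ is an open subgroup of $N$, and so it is closed in $G$. Put $D=G/K$. The fibres of $\pi:X\to D$ are the leaves. By Step 3, $D$ has a $G$-invariant complex structure for which $\pi$ is holomorphic.

The function $u_0$ descends to a bounded smooth psh function on $D$ that is strictly psh near $\pi(o)$. A sum of countably many $G$-translates, with sufficiently small positive coefficients, is bounded, smooth and strictly psh on all of $D$. By (Q3), $D$ is a bounded homogeneous domain. We realise it as a convex domain in $\mathbb C^d$ with $\pi(o)=0$.

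### Step 5. The fibration is a product

Let $\xi_1,\dots,\xi_m$ be a basis of $\mathfrak g$, and let $\varphi^j$ be the complex flow of $(\xi_j)_X$. By (1), the functions $T_{\pm(\xi_j)_X}$ descend to positive lower semicontinuous functions on $D$. They are therefore bounded away from zero over compact subsets of $D$.

The flows $\varphi^j$ project to local flows on $D$. Hence each point of $D$ has a neighbourhood $U$ such that
$$\Psi\big(\exp(t_1\xi_1)\cdots\exp(t_m\xi_m),x\big)=\varphi^1_{t_1}\circ\dots\circ\varphi^m_{t_m}(x)$$
is defined and holomorphic for all $x\in\pi^{-1}(U)$ and all $t$ in a fixed small polydisc. Here $t$ serves as a coordinate on $G_{\mathbb C}$ near $e$.

Near each point $(e,x)$, the map $\Psi$ is the local action of $G_{\mathbb C}$ given by Lie's second theorem. By the identity theorem, $\Psi(\cdot,x)$ relates the right-invariant field of each $\zeta\in\mathfrak g_{\mathbb C}$ to $\zeta_X$ on the whole polydisc.

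This yields a lifting property. Let $\zeta(s)$, $s\in[0,1]$, be a smooth path in $\mathfrak g_{\mathbb C}$, and let $\gamma:[0,1]\to D$ be an integral curve of the time-dependent field $\zeta(s)_D$. Solve $g'g^{-1}=\zeta(s)$ in $G_{\mathbb C}$. For $x\in\pi^{-1}(\gamma(s_0))$, the curve
$$s\mapsto\Psi(g(s)g(s_0)^{-1},x)$$
is an integral curve of $\zeta(s)_X$ lying over $\gamma$. By compactness it is defined for $|s-s_0|<\varepsilon$, with $\varepsilon$ independent of $s_0$ and $x$. So all such lifts exist on $[0,1]$, and they define a bijection between the fibres over $\gamma(0)$ and $\gamma(1)$.

Since $D$ is Stein, the surjection of holomorphic vector bundles $D\times\mathfrak g_{\mathbb C}\to TD$ splits. So there are holomorphic maps $\sigma_j:D\to\mathfrak g_{\mathbb C}$ with $\sigma_j(z)_D(z)=\partial/\partial z_j$. For $z\in D$, apply the lifting property to
$$\zeta(s)=\sum_j z_j\sigma_j(sz),\qquad\gamma(s)=sz.$$
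Let $\Theta(z,x)$ be the endpoint of the lift starting at $x\in F$. Then $\Theta:D\times F\to X$ is bijective. It is holomorphic because the differential equation depends holomorphically on $z$ and on the point. Hence $X\cong D\times F$.

### Step 6. The contractible case

If $X$ is contractible, so is $F$. Write $F=L/S$ with $L$ a simply connected complex group. The inclusion $S\subset L$ is then a homotopy equivalence. So maximal compact subgroups of $S$ and $L$ have the same dimension, and $S$ contains a maximal compact subgroup of $L$.

Such a subgroup is a compact real form of a Levi factor of $L$. Since $S$ is complex, it contains that Levi factor. The radical of $L$ is therefore transitive on $F$, with connected stabiliser. By (Q1), $F\cong\mathbb C^k$. ∎

## 4. Relative invariants of solvable groups

In this section $G$ is simply connected and solvable, and $\mathfrak q\subset\mathfrak g_{\mathbb C}$ is a complex subalgebra with $\mathfrak g+\mathfrak q=\mathfrak g_{\mathbb C}$. We allow $\mathfrak g\cap\mathfrak q\ne0$. Let $Q$ be the corresponding connected subgroup, and put
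$$Z=G_{\mathbb C}/Q,\qquad o=eQ,\qquad\Omega=G\cdot o.$$
By (Q1), $Z$ is biholomorphic to a complex vector space. The orbit $\Omega$ is open in $Z$.

Call a real-analytic function $f:Z\to\mathbb R$ *admissible* if it satisfies the following two conditions.

* **(a)** $f>0$ on $\Omega$, and $f(gz)=\chi(g)f(z)$ for some character $\chi:G\to\mathbb R_{>0}$.
* **(b)** For some $m$, $(\zeta_1)_Z\cdots(\zeta_m)_Zf=0$ for all $\zeta_1,\dots,\zeta_m\in[\mathfrak g_{\mathbb C},\mathfrak g_{\mathbb C}]$.

**Proposition 7.** *Suppose $\Omega$ is pseudoconvex and $f$ is admissible. Then $\Omega$ is contractible, and on $\Omega$ we have*
$$f=e^v\,r_1\cdots r_p\qquad(p\ge0).$$
*Here $v$ is pluriharmonic on all of $Z$, and each $r_j$ is a positive smooth function on $\Omega$ such that $-r_j$ is psh.*

*Proof.* We use induction on $\dim\mathfrak g$. If $\mathfrak g$ is abelian, then $G$ acts transitively on $Z=\mathfrak g_{\mathbb C}/\mathfrak q$ by translations. By (a), $\log f$ is real affine, and we are done.

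Otherwise, let $\mathfrak a\subset[\mathfrak g,\mathfrak g]$ be a minimal nonzero ideal of $\mathfrak g$. It is abelian. By Lie's theorem we can identify $\mathfrak a$ with $\mathbb R$ or $\mathbb C$ so that $\operatorname{Ad}(G)$ acts by scalars. Let $A\subset A_{\mathbb C}$ be the corresponding groups, and consider
$$\pi:Z\to Z'=G_{\mathbb C}/A_{\mathbb C}Q,\qquad o'=\pi(o),\qquad\Omega'=\pi(\Omega).$$
The spaces $Z'$ and $\Omega'$ are those attached to $\mathfrak g/\mathfrak a$ and the image of $\mathfrak q$. The fibres of $\pi$ are the $A_{\mathbb C}$-orbits, and $\pi$ is a trivial bundle by (Q1). By (a), $f$ is $A$-invariant. By (b), it is a real polynomial along each $A_{\mathbb C}$-orbit.

**Claim.** *One of the following holds.*

**(I)** *$\Omega=\pi^{-1}(\Omega')$, and $f$ is constant on the fibres over $\Omega'$.*

**(II)** *$\dim\mathfrak a=1$, and in an $A_{\mathbb C}$-equivariant trivialisation $Z=Z'\times\mathbb C$ we have*
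$$\Omega=\{(y,w):y\in\Omega',\ r>0\},\qquad r=\operatorname{Im}w-\phi(y),$$
*with $\phi$ smooth. The function $r$ transforms under $G$ by a positive character. For some integer $s\ge0$, the function $f/r^s$ is constant on the fibres of $\Omega\to\Omega'$.*

*Proof of the claim.* By equivariance, it suffices to check (I) over $o'$. Put $\mathfrak m=\mathfrak a_{\mathbb C}\cap\mathfrak q$. If $\mathfrak a+\mathfrak m=\mathfrak a_{\mathbb C}$, then $A$ is transitive on $\pi^{-1}(o')$ and (I) holds.

Suppose next that $\mathfrak a+\mathfrak m\neq\mathfrak a_{\mathbb C}$ and $\mathfrak m\ne0$. Then $\dim\mathfrak a=2$, and $\mathfrak m$ is the complexification of a real line in $\mathfrak a$. The holomorphic map
$$Z\to\mathbb P(\mathfrak a_{\mathbb C}),\qquad gQ\mapsto\operatorname{Ad}(g)\mathfrak m$$
sends the open set $\Omega$ into the circle $\mathbb P(\mathfrak a)$, so it is constant. The real line is then an ideal, contradicting minimality.

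It remains to treat $\mathfrak m=0$. The fibre $A_{\mathbb C}/(A_{\mathbb C}\cap Q)$ is simply connected by (Q1), so the discrete group $A_{\mathbb C}\cap Q$ is trivial. Hence the normal subgroup $A_{\mathbb C}$ acts freely. A holomorphic section of $\pi$ gives $Z=Z'\times\mathfrak a_{\mathbb C}$, with
$$g(y,w)=(gy,\operatorname{Ad}(g)w+c(g,y)).$$
In particular, $G$ acts affinely on the imaginary part of $w$.

By $A$-invariance, the fibre of $\Omega$ over $y\in\Omega'$ is a tube $\mathfrak a+iB_y$. By (Q4), the components of $B_y$ are convex. The set $B=B_{o'}$ is an orbit of the stabiliser $G_{o'}$, and its components are open orbits of the identity component of $G_{o'}$. Let $\mathfrak s$ be the Lie algebra of affine vector fields on $\mathfrak a$ induced by $G_{o'}$. Let $\mathfrak t\subset\mathfrak a$ be its subspace of translations. We distinguish three cases.

*Case $\mathfrak t=\mathfrak a$.* Here $B=\mathfrak a$. On the fibre, $f$ is a polynomial in $\operatorname{Im}w$ that every translation multiplies by a constant. So it is constant, and (I) holds.

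*Case $\operatorname{codim}\mathfrak t=2$.* Here $\mathfrak a=\mathbb C$, and taking linear parts embeds $\mathfrak s$ in $\mathbb C$. So $\mathfrak s$ is abelian, and it is two-dimensional because it has an open orbit. Its elements then have a common zero, and the only open orbit is a punctured plane. This contradicts convexity.

*Case $\operatorname{codim}\mathfrak t=1$.* The linear parts of $\mathfrak s$ preserve $\mathfrak t$, so they are real scalars. Since there is an open orbit, $\mathfrak s$ is spanned by $\mathfrak t$ and the Euler field centred at some point $a_0$. Thus $B$ is one of the two open half-spaces bounded by $a_0+\mathfrak t$, or their union.

We show that $\dim\mathfrak a=2$ is impossible in this last case. Transport a component of $B$ by a smooth section of $G\to\Omega'$ over a small ball $U$ around $o'$. We obtain a component of $\Omega\cap\pi^{-1}(U)$ of the form
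$$\{\rho<0\},\qquad\rho(y,w)=\phi(y)-\ell_y(\operatorname{Im}w).$$
Here $\phi$ is smooth, and $\ell_y$ is a smooth family of unit covectors on the plane $\mathfrak a$. This component is pseudoconvex. So along $\{\rho=0\}$ the complex Hessian of $\rho$ is semipositive on $\ker\partial\rho$.

Fix $y\in U$, a boundary point over $y$, and a nonzero vector $e\in\ker\ell_y\subset\mathfrak a$. The vector $(0,e)$ lies in $\ker\partial\rho$. It is null for the Hessian because $\rho$ is affine in $w$. By Cauchy–Schwarz it is orthogonal to every $(Y,W)\in\ker\partial\rho$. Every tangent vector $Y$ of $U$ occurs in such a pair, since $\ell_y\neq0$.

The Hessian pairing of $(Y,W)$ with $(0,e)$ equals $\frac1{2i}(\partial_Y\ell)(e)$. Since $\ell$ is real, we get $(d\ell)_y(e)=0$. Since $\ell$ is a unit covector in a plane, $(d\ell)_y=0$. So the direction of the line $\partial B_y$ is constant near $o'$. But the direction of $\partial B_{go'}$ is $\operatorname{Ad}(g)\mathfrak t$. Hence $\mathfrak t$ is an ideal, contradicting minimality.

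So $\dim\mathfrak a=1$, and $\operatorname{Ad}(g)$ acts on $\mathfrak a$ by a positive scalar $\alpha(g)$. Since $G$ preserves the orientation of $\mathfrak a$, each $B_y$ is a single half-line, and all these half-lines point the same way. For a suitable generator of $\mathfrak a$ we have $B_y=(\phi(y),\infty)$. Local sections of $G\to\Omega'$ show that $\phi$ is smooth, and clearly $r(gz)=\alpha(g)r(z)$.

On the fibre over $o'$, the function $f$ is a polynomial in $r$ and an eigenfunction of $r\,\partial/\partial r$. It is therefore a multiple of $r^s$ for some integer $s\ge0$. Equivariance gives (II). This proves the claim.

*The induction step.* In both cases $\Omega$ is homeomorphic to the product of $\Omega'$ and a Euclidean space.

In both cases $\Omega'$ is also pseudoconvex. In case (I), this holds because $\Omega$ is biholomorphic to the product of $\Omega'$ and the fibre. In case (II), it holds because $\Omega'\times\mathbb C$ is the increasing union of the translates $\Omega-(0,it)$, $t>0$. In case (II), moreover, the Levi condition says that $\phi$ is psh. So $-r$ is psh.

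Put $f'=f$ in case (I), and
$$f'=\frac1{s!}\Big(\frac{\partial}{\partial\operatorname{Im}w}\Big)^sf$$
in case (II). This function is real-analytic on all of $Z$, and in case (II) it equals $f/r^s$ on $\Omega$. The fields of $\mathfrak a_{\mathbb C}$ annihilate $f'$ on $\Omega$, hence on $Z$. So $f'$ descends to a real-analytic function on $Z'$.

This function satisfies (a), first on $\Omega'$ and then on $Z'$ by analyticity. It satisfies (b) because $\partial/\partial\operatorname{Im}w$ is the field of an element of $\mathfrak a_{\mathbb C}\subset[\mathfrak g_{\mathbb C},\mathfrak g_{\mathbb C}]$.

By induction, $\Omega'$ is contractible and $f'$ has a factorisation of the required form. Pull it back to $\Omega$, and in case (II) add $s$ factors equal to $r$. ∎

## 5. Left-invariant complex structures

Let $G$ be simply connected and solvable of dimension $2n$, with a left-invariant complex structure $J$. We apply Section 4 with $\mathfrak q=\mathfrak g^{0,1}$.

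*Snow's map* is $\Phi:G\to Z\cong\mathbb C^n$, $g\mapsto go$. It is equivariant, and its differential identifies $(\mathfrak g,J)$ with $T_oZ$. So it is a holomorphic covering of $\Omega=G/(G\cap Q)$.

The function $P$ in the next lemma compares right Haar measure with a holomorphic volume form. The idea is analogous to the completeness criterion for left-invariant affine structures in [GH].

**Lemma 8.** *There is an admissible function $P$ that vanishes on $\partial\Omega$ and has the following property. For each $x\in\mathfrak g$, the Laplacian at $t=0$ of*
$$t\mapsto-\log P(\exp(tx)\,o),\qquad t\in\mathbb C,$$
*equals $b(x)$.*

*Proof.* Choose a full flag of ideals in $\mathfrak g_{\mathbb C}$. Its image in $\mathfrak g_{\mathbb C}/\mathfrak q$ is $\mathfrak q$-invariant. So the determinant of the action of $Q$ on $T_oZ$ is the restriction of a character $\delta:G_{\mathbb C}\to\mathbb C^*$, namely a product of $n$ of the diagonal characters of $\operatorname{Ad}$. Consequently there is a nowhere vanishing holomorphic $n$-form $\nu$ on $Z$ with $g^*\nu=\delta(g)\nu$. Put $\mu=i^{n^2}\nu\wedge\bar\nu$.

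For $w=\zeta_1\wedge\dots\wedge\zeta_{2n}\in\bigwedge^{2n}_{\mathbb R}\mathfrak g_{\mathbb C}$, put $f_w=\mu\big((\zeta_1)_Z,\dots,(\zeta_{2n})_Z\big)$, and extend linearly in $w$. These functions are real-analytic and satisfy
$$f_w(gz)=|\delta(g)|^2f_{\operatorname{Ad}(g^{-1})w}(z)\qquad(g\in G_{\mathbb C}).\tag{2}$$
Let $P=f_w$, where $w$ is the wedge product of a basis of $\mathfrak g$, ordered so that $P(o)>0$. Then
$$P(gz)=|\delta(g)|^2(\det\operatorname{Ad}g)^{-1}P(z)\qquad(g\in G),\tag{3}$$
which gives (a). Condition (b) follows from (2), because $\delta$ is trivial on the commutator group and that group acts unipotently on $\bigwedge^{2n}_{\mathbb R}\mathfrak g_{\mathbb C}$.

We have $P(z)\ne0$ exactly when the $G$-orbit of $z$ is open. So $P$ vanishes on $\partial\Omega$.

Finally, put $S=\operatorname{ad}_x$ and $s=\operatorname{Im}t$. By (2) and (3), $\log P(\exp(tx)o)$ is the sum of a real affine function of $t$ and
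$$\log\det(\cos sS-J\sin sS)=-s\operatorname{tr}(JS)-\frac{s^2}2\Big(\operatorname{tr}(S^2)+\operatorname{tr}\big((JS)^2\big)\Big)+O(s^3).$$
This gives the stated Laplacian. ∎

Put $\omega=i\partial\bar\partial(-\log P)$ on $\Omega$. This form is $G$-invariant by (3). By Lemma 8, its quadratic form at $o$ is a positive multiple of $b$.

### Proof of Theorem 2

*1 ⇒ 2.* Since $\Phi$ is a covering of $\Omega$, the boundary distance of the Riemann domain $\Phi:G\to\mathbb C^n$ is the pull-back of the boundary distance of $\Omega$. By (Q4), $\Omega$ is pseudoconvex. Proposition 7 gives $P=e^vr_1\cdots r_p$, and so
$$\omega=\sum_j\left(\frac{i\partial\bar\partial(-r_j)}{r_j}+\frac{i\,\partial r_j\wedge\bar\partial r_j}{r_j^2}\right)\ge0.\tag{4}$$

*2 ⇒ 3.* The function $-\log P$ is psh and tends to $+\infty$ at $\partial\Omega$. So $\max(-\log P,|z|^2)$ is a psh exhaustion of $\Omega$. By Proposition 7, $\Omega$ is contractible. Hence the covering $\Phi:G\to\Omega$ is a biholomorphism, and Theorem 3 applies.

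*3 ⇒ 1.* Bounded homogeneous domains are Stein, since they have convex realisations.

*The value of $k$.* Assume these conditions, so that $G\cong\Omega\cong D\times\mathbb C^k$ and (4) holds. By Liouville's theorem, the negative psh functions $-r_j$ are constant on each $\{z\}\times\mathbb C^k$. So the semipositive form $\omega$ restricts to zero on these submanifolds, and $\dim_{\mathbb C}\ker\omega\ge k$.

Conversely, $\ker\omega$ is an invariant integrable complex distribution. Its leaf through $o$ is $K_1o$ for a connected subgroup $K_1\subset G$. By (Q1), this leaf is closed in $\Omega$. By (4), all $r_j$ are constant on it, so there $P=Ce^v$ for a constant $C>0$. Since $v$ is continuous on $Z$ and $P=0$ on $\partial\Omega$, the leaf is closed in $Z$.

Its tangent spaces are complex, so the leaf is open in the orbit $(K_1)_{\mathbb C}\,o$. Being also closed, it equals that orbit. By Liouville's theorem its projection to $D$ is constant. Hence $\dim_{\mathbb C}\ker\omega\le k$. ∎

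If $b=0$, the leaf in this argument is $\Omega$ itself. So $\Omega$ is closed in $Z$, and $\Phi:G\to Z$ is a biholomorphism.

### Proof of Theorem 1

On any Lie algebra, integrability of $J$ says that
$$\operatorname{ad}_{Jy}J-J\operatorname{ad}_{Jy}=\operatorname{ad}_y+J\operatorname{ad}_yJ.$$
Multiplying by $\operatorname{ad}_x$ and taking traces gives
$$\operatorname{tr}(J\operatorname{ad}_{[x,Jy]})=\operatorname{tr}(\operatorname{ad}_x\operatorname{ad}_y)+\operatorname{tr}(J\operatorname{ad}_xJ\operatorname{ad}_y).$$
The right side is the polarisation of $b$. So the trace condition is equivalent to $b=0$.

By Liouville's theorem, $D\times\mathbb C^k\cong\mathbb C^n$ only if $D$ is a point. Theorem 2 and the remark following its proof therefore settle the case of simply connected solvable groups.

It remains to show that $(G,J)\cong\mathbb C^n$ forces $G$ to be simply connected and solvable. Such a $G$ is contractible, so it is simply connected and contains no circle subgroup.

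Let $G$ act on $X=(G,J)$ by left translations. By Lemma 6 and Liouville's theorem, each $T_{\xi_X}$ is constant. It decreases at unit speed along the flow of $J\xi_X$, so it is infinite. By (Q2), $G_{\mathbb C}$ acts on $X$, and the action of $G$ factors through the natural homomorphism $G\to G_{\mathbb C}$. This homomorphism is injective because $G$ acts freely.

A Levi subgroup of $G$ therefore injects into a connected complex semisimple group, and so it is linear. A nontrivial connected linear semisimple group contains a circle. Hence the Levi subgroup is trivial, and $G$ is solvable. ∎

### Proof of Corollary 4

All diagonal characters of $\operatorname{Ad}$ have modulus one on $G$. By (3), $P$ is constant on $\Omega$. So $b=0$, and Theorem 1 applies. ∎

### Proof of Corollary 5

The manifold $M$ is compact and $G$ is unimodular. By the definition of $P$, the volume form $\Phi^*(\mu/P)$ is constant on a right-invariant frame. It is thus a Haar measure, and it descends to $M$. In the induced metric on $K_M$ we have $|\nu|^2=P$. So the curvature form of $K_M$ is the invariant form induced by $\omega$.

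If $b\ge0$, then $K_M$ is semipositive and hence pseudo-effective. Conversely, suppose that $\omega+i\partial\bar\partial u\ge0$ as a current, for some $u\in L^1(M)$.

Let $\theta$ be an invariant $(n-1,0)$-form, and put $\sigma=i^{(n-1)^2}\theta\wedge\bar\theta$. The form $\partial\bar\partial\sigma$ is invariant, exact and of top degree, so it is zero. Pairing the current with $\sigma$ gives $\int_M\omega\wedge\sigma\ge0$. By invariance, $\omega\wedge\sigma\ge0$ pointwise. This holds for all $\theta$, so $\omega\ge0$.

Applying the same argument to both $\omega$ and $-\omega$ shows that the Bott–Chern class of $\omega$ vanishes only if $\omega=0$. Now use Theorems 1 and 2. ∎

## 6. Examples and sharpness

**Kanda's counterexample.** In [K2], $\mathfrak g_{\mathbb C}$ has a basis $T_j,X_j,Y_j$ ($j=1,2$), and conjugation exchanges the indices. The nonzero brackets are $[T_j,X_j]=X_j$ and $[T_j,Y_j]=-Y_j$, and $\mathfrak g^{0,1}=\langle T_1+X_1,T_2,Y_2\rangle$.

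For $x=X_1+X_2$ we have $\operatorname{ad}_x^2=0$, and the nonzero eigenvalues of $J\operatorname{ad}_x$ are $\pm2i$. So $b(x)=-8$, and Theorem 2 recovers the failure of Steinness. This manifold is contractible and homogeneous, so pseudoconvexity cannot be dropped from Theorem 3.

**Solvability cannot be dropped from Theorem 2.** Let $G=(SU(2)\times\mathbb R)\ltimes V$. Here $V=\mathbb R^4$ is the standard representation of $SU(2)$, and the generator $c$ of $\mathbb R$ acts as $3\cdot\mathrm{id}$. Let $h,e,f$ be the standard basis of $\mathfrak{sl}_2(\mathbb C)$, so that $\bar h=-h$ and $\bar e=-f$. Let $V_\pm\subset V_{\mathbb C}$ be the $(\pm1)$-eigenspaces of $h$, and choose $0\neq v\in V_-$. Since $[h+c,e+v]=2(e+v)$, the space
$$\mathfrak g^{0,1}=\langle h+c,\ e+v\rangle\oplus V_+$$
is a subalgebra. It is complementary to its conjugate, so it defines a left-invariant complex structure $J$.

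The space $G_{\mathbb C}/G^{0,1}$ is the quotient of $SL_2(\mathbb C)\times(V_{\mathbb C}/V_+)$ by the action $(g,w)\mapsto(g\exp(te),w+tv)$. It is therefore $SL_2(\mathbb C)\times\mathbb C$. It fibres over $\mathbb C^2\setminus\{0\}$. The group $SU(2)\times\mathbb R$ is simply transitive on this base, and $V$ is simply transitive on each fibre. Hence $(G,J)\cong SL_2(\mathbb C)\times\mathbb C$, which is Stein.

Now take $x=e-f$. Both $J$ and $\operatorname{ad}_x$ preserve $V$. On $V$ they anticommute and $\operatorname{ad}_x^2=-1$, which contributes $-8$ to $b(x)$. On $\mathfrak g/V$ both are skew-symmetric for a suitable inner product, so the contribution is at most $0$. Thus $b(x)<0$ although $(G,J)$ is Stein.
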